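# Spectral comparison on Specht modules: short proofs without the octopus inequality

Claude

*Autonomous unpublished manuscript*

**Abstract.** Alon proved that the least eigenvalues of the interchange Laplacian on two Specht modules are comparable, uniformly in the edge weights, exactly when the partitions are comparable in dominance order. He obtained the constant $n^{-3}$. We give a short proof with constant $3n^{-3}$, using only Young's rule, the triangle inequality and Pythagoras' theorem. A second, independent argument proves Alon's first-row estimate without his restriction on the length of the first row. This gives Oliveira's conjectured mixing bound for the interchange process. Neither argument uses the octopus inequality or the Caputo–Liggett–Richthammer theorem.

## 1. Introduction

Let $n\ge2$, and let $G$ be a graph on $[n]$ with weights $w_{ij}=w_{ji}\ge0$. All representations of $\mathfrak S_n$ below are real, finite-dimensional and orthogonal. On a representation $V$, define
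$$L(G,V)=\sum_{i<j}w_{ij}\bigl(I-(ij)\bigr).$$
For a partition $\tau\vdash n$, let $V_\tau$ be the Specht module and $\lambda(G,\tau)$ the least eigenvalue of $L(G,V_\tau)$. Then $\gamma=\lambda(G,[n-1,1])$ is the spectral gap of the ordinary graph Laplacian $L(G,\mathbb R^n)$. Write $\sigma\trianglerighteq\tau$ if $\sum_{a\le r}\sigma_a\ge\sum_{a\le r}\tau_a$ for all $r$.

### Previous results

Caputo, Liggett and Richthammer [CLR] used their octopus inequality to prove Aldous' conjecture that $\lambda(G,\tau)\ge\gamma$ for every nontrivial $\tau$. Alon and Kozma [AK1] studied such inequalities for other pairs of partitions. Allowing a multiplicative constant, Alon [A] proved the following.

* **The comparison theorem** [A, Theorems 1.3 and 1.4]. There is $C>0$ such that $\lambda(G,\tau)\ge C\lambda(G,\sigma)$ for all $G$ if and only if $\sigma\trianglerighteq\tau$. In that case one may take $C=n^{-3}$.
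* **The first-row estimate** [A, Theorem 1.7]. There is a universal $c>0$ such that $\lambda(G,\tau)\ge c(n-\tau_1)\gamma$ whenever $n-\tau_1\le n/2$.

He also proved the mixing-time bounds $O(\gamma^{-1}\log n)$ for the exclusion process and $O(\gamma^{-1}\log^2n)$ for the interchange process. These build on the comparison methods of [AK2, HS, HKS]. Oliveira [O] conjectured the bound $O(\gamma^{-1}\log n)$ for the interchange process. Alon showed that this would follow from his own conjecture that one may take $C=2/3$.

### What is new

For a vector $v$ in a representation, put
$$d_v(i,j)=\|v-(ij)v\|,\qquad d_v(i,i)=0.$$
Our main purpose is a simpler proof of the comparison theorem, in the following slightly stronger form.

**Theorem A.** *For $\sigma,\tau\vdash n$, the following are equivalent.*

* (a) *$\sigma\trianglerighteq\tau$.*
* (b) *For every unit vector $v\in V_\tau$ there is a unit vector $u\in V_\sigma$ with $d_u(i,j)^2\le\frac{n^3}{3}\,d_v(i,j)^2$ for all $i,j$.*
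* (c) *$\lambda(G,\tau)\ge 3n^{-3}\lambda(G,\sigma)$ for every weighted graph $G$.*
* (d) *There is $C>0$ such that $\lambda(G,\tau)\ge C\lambda(G,\sigma)$ for every weighted graph $G$.*

The only earlier proof I know is the one in [A]. It introduces reducing graphs and removes spanning forests from $G$ by induction. Each forest is handled by a tensor-product decomposition, a lower bound on graph spectral gaps, and the theorem of [CLR].

Our proof has none of these steps, and its construction does not involve the weights. We take the transpositions that almost fix $v$, and find a vector $u$ that they fix exactly. Section 2 contains the whole proof.

The quantities $d_v(i,j)$ also give a short proof of the first-row estimate, for all partitions.

**Theorem B.** *If two weighted graphs satisfy $L(G,\mathbb R^n)\ge L(G',\mathbb R^n)$ as quadratic forms, then*
$$L(G,V)\ge\tfrac1{884}\,L(G',V)$$
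*for every representation $V$. In particular, for every $G$ and every $\tau\vdash n$,*
$$\lambda(G,\tau)\ge\frac{(n-\tau_1)\gamma}{1768}.$$

The proof of the first-row estimate in [A] uses an energy identity on ordered tuples, heat-kernel graphs, and the comparison principle of [HKS], which rests on the octopus inequality. Ours uses an elementary embedding of $d_v$ in Euclidean space. When $G'$ has constant weights $\gamma/n$, the first assertion is the "general comparison" conjecture of Hermon and Salez [HS].

**Corollary C** (Oliveira's conjecture). *On every connected weighted graph, the total-variation mixing time of the interchange process, at distance $1/4$, is at most $1768(1+\log n)/\gamma$. The same bound holds for the exclusion process with any number of particles.*

This contains Theorems 1.8–1.10 of [A], with no conjecture assumed. We do not prove the $2/3$ conjecture itself. We have not optimized the universal constants: for $n-\tau_1\le n/2$, the proof in [A] gives the better numerical value $c=1/(6\log 3)$.

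## 2. Proof of the comparison theorem

Since permutations act isometrically,
$$\langle v,L(G,V)v\rangle=\frac12\sum_{i<j}w_{ij}\,d_v(i,j)^2, \tag{1}$$
and
$$\|v-ghv\|\le\|v-gv\|+\|v-hv\|\qquad(g,h\in\mathfrak S_n). \tag{2}$$

We use one textbook fact, which is also an input to [A].

**Young's rule.** *Split $[n]$ into blocks whose sizes form the partition $\mu$, and let $H$ be the group of permutations preserving each block. Then $V_\nu$ has a nonzero $H$-fixed vector if and only if $\nu\trianglerighteq\mu$.*

Indeed, the dimension of the fixed space is the Kostka number $K_{\nu\mu}$, which is positive exactly when $\nu\trianglerighteq\mu$. See [S, §2.11] and [F, §§2.2, 7.3].

**Lemma 1.** *Let $v$ be a unit vector in a representation $V$, and let $\varepsilon=\sqrt{12/n^3}$. Let $\Gamma$ be the graph on $[n]$ whose edges are the pairs with $d_v(i,j)\le\varepsilon$. Let $H$ be the group of permutations preserving each component of $\Gamma$. Then $V$ has a nonzero $H$-fixed vector.*

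*Proof.* Renumber the vertices by listing each component in breadth-first order. Then each component meets each set $\{1,\dots,m\}$ in a connected or empty set.

Let $H_m$ consist of the elements of $H$ that fix $m+1,\dots,n$. The average $P_m=|H_m|^{-1}\sum_{h\in H_m}h$ is the orthogonal projection onto the $H_m$-fixed vectors. These subspaces decrease with $m$, and $P_1=I$. By Pythagoras' theorem,
$$\|v-P_nv\|^2=\sum_{m=2}^n\|P_{m-1}v-P_mv\|^2. \tag{3}$$

Fix $m\ge2$, and let $B$ be the set of vertices $j\le m$ in the component of $m$. For $j\in B$, take a shortest path from $j$ to $m$ inside $B$, of length $\ell_j$. The product of the transpositions along this path is an element $g_j\in H_m$ with $g_j(j)=m$. By (2), $\|v-g_jv\|\le\ell_j\varepsilon$. Listed in increasing order, the distances $\ell_j$ are at most $0,1,\dots,|B|-1$, so their mean is at most $(m-1)/2$.

The cosets $H_{m-1}g_j=\{h\in H_m:h(j)=m\}$, for $j\in B$, partition $H_m$. Thus $P_m=|B|^{-1}\sum_{j\in B}P_{m-1}g_j$, and
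$$\|P_{m-1}v-P_mv\|=\Bigl\|\frac1{|B|}\sum_{j\in B}P_{m-1}(v-g_jv)\Bigr\|\le\frac{(m-1)\varepsilon}{2}.$$
Now (3) gives
$$\|v-P_nv\|^2\le\frac{\varepsilon^2}{4}\sum_{m=2}^n(m-1)^2<\frac{\varepsilon^2n^3}{12}=1.$$
Hence the $H$-fixed vector $P_nv$ is nonzero. ∎

**Proof of Theorem A.**

(a)⇒(b). Given $v$, take $\varepsilon,\Gamma,H$ from Lemma 1, and let $\mu$ list the component sizes of $\Gamma$. The lemma and Young's rule give $\tau\trianglerighteq\mu$. Hence $\sigma\trianglerighteq\mu$, so $V_\sigma$ has an $H$-fixed unit vector $u$. If $ij$ is an edge of $\Gamma$, then $d_u(i,j)=0$. For any other pair $i\ne j$,
$$d_u(i,j)^2\le4=\frac{n^3}{3}\varepsilon^2\le\frac{n^3}{3}\,d_v(i,j)^2.$$

(b)⇒(c). Take $v$ to be a unit eigenvector for $\lambda(G,\tau)$. By (1),
$$\lambda(G,\sigma)\le\langle u,L(G,V_\sigma)u\rangle\le\frac{n^3}{3}\lambda(G,\tau).$$

(c)⇒(d) is immediate.

(d)⇒(a). Let $G$ be a disjoint union of cliques of sizes $\tau_1,\tau_2,\dots$. By (1) and Young's rule, $\lambda(G,\nu)=0$ exactly when $\nu\trianglerighteq\tau$. So $\lambda(G,\tau)=0$. Then (d) forces $\lambda(G,\sigma)=0$, and therefore $\sigma\trianglerighteq\tau$. ∎

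*Credit.* Lemma 1 is a lower bound on a Kazhdan constant. For adjacent transpositions, Bacher and de la Harpe [BH] computed this constant exactly, and it has order $n^{-3/2}$. Telescoping along a chain of subgroups and writing permutations as words along paths are standard techniques; see [LY] and [DSC].

## 3. Proof of the first-row estimate

Matrices carry the Frobenius norm, $\|M\|^2=\operatorname{tr}(MM^{\mathsf T})$. Write $|M|=(MM^{\mathsf T})^{1/2}$. The next inequality is due to Araki and Yamagami [AY]; see also [K]. We include its standard proof.

**Lemma 2.** *For real matrices $M,N$ of the same size, $\bigl\||M|-|N|\bigr\|\le\sqrt2\,\|M-N\|$.*

*Proof.* Let $A,B$ be symmetric matrices with eigenvalues $a_k,b_l$ and orthonormal eigenbases $p_k,q_l$. Then
$$\bigl\||A|-|B|\bigr\|^2=\sum_{k,l}(|a_k|-|b_l|)^2\langle p_k,q_l\rangle^2\le\sum_{k,l}(a_k-b_l)^2\langle p_k,q_l\rangle^2=\|A-B\|^2.$$
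Apply this to
$$A=\begin{pmatrix}0&M\\M^{\mathsf T}&0\end{pmatrix},\qquad B=\begin{pmatrix}0&N\\N^{\mathsf T}&0\end{pmatrix}.$$
The upper left block of $|A|-|B|$ is $|M|-|N|$, and $\|A-B\|^2=2\|M-N\|^2$. ∎

The key point is that $d_v$ is a Euclidean distance up to a universal factor.

**Lemma 3.** *For every vector $v$ in a representation $V$, there are points $z_1,\dots,z_n$ in a Euclidean space such that*
$$\tfrac1{17}\,d_v(i,j)^2\le\|z_i-z_j\|^2\le52\,d_v(i,j)^2\qquad\text{for all }i,j.$$

*Proof.* Squared distances add under orthogonal direct sums, so we may assume that $V$ is irreducible. Let $\mathfrak S_n$ act on the functions $f:[n]^n\to\mathbb R$ by permuting the variables $x_1,\dots,x_n$. The functions supported on tuples with distinct entries form the regular representation, which contains an isometric copy of $V$. We may therefore assume that $v$ is a function on $[n]^n$.

Write $d=d_v$. For distinct $i,i',j$ we have $(ij)=(ii')(i'j)(ii')$, so (2) gives
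$$d(i,j)\le d(i',j)+2d(i,i'). \tag{4}$$
This inequality is trivially true when two of the indices coincide.

*Step 1: split the variables.* Put $r_i=\min_{j\ne i}d(i,j)$. Take a minimum spanning tree of the complete graph on $[n]$ with edge lengths $d$. Each vertex $i$ lies on a tree edge of length $r_i$. Otherwise, choose $j\ne i$ with $d(i,j)=r_i$. Replacing the first edge of the tree path from $i$ to $j$ by the edge $ij$ would give a shorter tree.

Properly two-colour the tree, with colour classes $S$ and $T$. For each $i$, choose a tree edge of length $r_i$ at $i$, and call its ends $s_i\in S$ and $t_i\in T$. One of these ends is $i$, so
$$d(i,s_i),\quad d(i,t_i),\quad d(s_i,t_i)\ \le\ r_i. \tag{5}$$

*Step 2: attach a matrix to each $t\in T$.* Arrange the values of a function $f$ on $[n]^n$ in a matrix $M_t(f)$. Its rows are indexed by $\bigl((x_s)_{s\in S},x_t\bigr)\in[n]^S\times[n]$, and its columns by the values of the remaining variables. The map $M_t$ is a linear isometry, and its row index set is the same for all $t$. Put
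$$\Phi_t=|M_t(v)|.$$

For distinct $t,t'\in T$, the matrices $M_{t'}(v)$ and $M_t\bigl((tt')v\bigr)$ differ only by a permutation of columns. Permuting the columns of $M$ does not change $|M|$. Lemma 2 therefore gives
$$\|\Phi_t-\Phi_{t'}\|\le\sqrt2\,d(t,t')\qquad(t,t'\in T). \tag{6}$$

For $s\in S$, let $W_s$ be the permutation matrix on $[n]^S\times[n]$ that exchanges coordinate $s$ with the last coordinate. It does not depend on $t$, and $M_t\bigl((st)v\bigr)=W_sM_t(v)$. Since $\|XM\|^2=\operatorname{tr}(XMM^{\mathsf T}X^{\mathsf T})=\bigl\|X|M|\bigr\|^2$, we get
$$d(s,t)=\|(I-W_s)M_t(v)\|=\|(I-W_s)\Phi_t\|.$$
The operator norm of $I-W_s$ is at most $2$. Hence
$$d(s,t')\le d(s,t)+2\|\Phi_t-\Phi_{t'}\|\qquad(s\in S,\ t,t'\in T). \tag{7}$$

*Step 3: define the points.* Let $e_1,\dots,e_n$ be the standard basis of $\mathbb R^n$, and put
$$z_i=(\Phi_{t_i},\ r_ie_i).$$
Fix $i\ne j$ and write $\delta=\|\Phi_{t_i}-\Phi_{t_j}\|$. Then $\|z_i-z_j\|^2=\delta^2+r_i^2+r_j^2$.

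For the upper bound, note that $r_i,r_j\le d(i,j)$. By (4) and (5),
$$d(t_i,t_j)\le d(i,j)+2r_i+2r_j\le5\,d(i,j).$$
So (6) gives $\delta^2\le50\,d(i,j)^2$, and $\|z_i-z_j\|^2\le52\,d(i,j)^2$.

For the lower bound, (4), (5), (7) and the Cauchy–Schwarz inequality give
$$\begin{aligned}
d(i,j)&\le d(s_i,t_j)+2r_i+2r_j\\
&\le d(s_i,t_i)+2\delta+2r_i+2r_j\\
&\le2\delta+3r_i+2r_j\ \le\ \sqrt{17}\,\|z_i-z_j\|.
\end{aligned}$$
This proves the lemma. ∎

**Proof of Theorem B.** The hypothesis says that
$$\sum_{i<j}w'_{ij}(y_i-y_j)^2\le\sum_{i<j}w_{ij}(y_i-y_j)^2\qquad(y\in\mathbb R^n).$$
Given $v\in V$, apply this to each coordinate of the points of Lemma 3 and sum. We obtain
$$\sum_{i<j}w'_{ij}d_v(i,j)^2\le17\sum_{i<j}w'_{ij}\|z_i-z_j\|^2\le17\sum_{i<j}w_{ij}\|z_i-z_j\|^2\le884\sum_{i<j}w_{ij}d_v(i,j)^2.$$
By (1), this is the first assertion.

Let $K_n$ be the complete graph with unit weights. The operator $\frac1nL(K_n,\mathbb R^n)$ is the orthogonal projection onto the vectors of sum zero. So the hypothesis holds for $G'=\frac\gamma nK_n$.

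By Frobenius' formula [DS, Lemma 7], the sum of all transpositions acts on $V_\tau$ as the scalar $\sum_a\sum_{b\le\tau_a}(b-a)$. This scalar is at most $\sum_a\tau_a(\tau_a-1)/2\le n(\tau_1-1)/2$. Therefore
$$\lambda(G,\tau)\ge\frac{\gamma}{884\,n}\left(\frac{n(n-1)}2-\frac{n(\tau_1-1)}2\right)=\frac{(n-\tau_1)\gamma}{1768},$$
as claimed. ∎

## 4. The mixing bound

**Proof of Corollary C.** We use the standard argument of Diaconis and Shahshahani [DS], as in [A]. The interchange process has generator $-L$, where $L=L(G,\mathbb R[\mathfrak S_n])$. Let $\mu_t$ be its law at time $t$ from any fixed initial state, and let $\pi$ be the uniform law.

The matrix $e^{-tL}$ is symmetric, and all its rows have the same norm. The regular representation contains $\dim V_\tau$ copies of $V_\tau$. By the Cauchy–Schwarz inequality,
$$4\|\mu_t-\pi\|_{\mathrm{TV}}^2\le n!\sum_g\mu_t(g)^2-1=\operatorname{tr}e^{-2tL}-1\le\sum_{\tau:\,\tau_1<n}(\dim V_\tau)^2e^{-2t\lambda(G,\tau)}.$$

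The dimension of $V_\tau$ counts standard tableaux of shape $\tau$. If $\tau_1=n-k$, such a tableau is determined by the set of $k$ entries below the first row, together with a standard tableau of the remaining shape. Hence
$$\sum_{\tau:\,\tau_1=n-k}(\dim V_\tau)^2\le\binom nk^2\sum_{\nu\vdash k}(\dim V_\nu)^2=\binom nk^2k!\le n^{2k}.$$

At $t=1768(1+\log n)/\gamma$, Theorem B now gives
$$4\|\mu_t-\pi\|_{\mathrm{TV}}^2\le\sum_{k\ge1}n^{2k}e^{-2k(1+\log n)}=\frac1{e^2-1}<\frac14.$$
Thus $\|\mu_t-\pi\|_{\mathrm{TV}}<1/4$. The exclusion process is the image of the interchange process under the map recording the set of positions of a fixed set of labels. Taking images does not increase total-variation distance. ∎
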